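\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{example}[equation]{Example}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\KZ}{\mathrm{KZ}}
\newcommand{\triv}{\mathsf{triv}}
\newcommand{\sgn}{\mathsf{sgn}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
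\DeclareMathOperator{\re}{Re}

\title{Simplicity of spherical rational Cherednik algebras and the permutohedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use a positivity property of the Euler element that survives parabolic restriction to study when the spherical subalgebra of a rational Cherednik algebra is simple. First, for every complex reflection group $W$ we prove simplicity whenever the real part of the parameter lies in a product of permutohedra. This polytope meets every class of real parameters modulo integral shifts, so every Hecke parameter comes from a totally aspherical one, a result that Losev had obtained for $G(\ell,1,n)$. It also follows that the canonical quantization of $(\h\oplus\h^*)/W$ is simple, as conjectured by Losev, Mason-Brown and Matvieievskyi. Second, we prove for every $W$ that the parameters where simplicity fails form a union of hyperplanes. Third, we list these hyperplanes for all finite Coxeter groups and for $G(\ell,p,n)$ with $n\geq3$.
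\end{abstract}

\maketitle

\section{Motivation and summary of results}

\subsection{Motivation}
Let $W\subset GL(\h)$ be a complex reflection group, $\bH_\la$ its rational Cherednik algebra at $t=1$, and $\be=|W|^{-1}\sum_w w$. The spherical subalgebras $U_\la=\be\bH_\la\be$ are the filtered quantizations of $(\h\oplus\h^*)/W$ \cite{LosevDef}. The algebra $\bH_\la$ is simple exactly when the associated Hecke algebra is semisimple, see \cite{BC}. The algebra $U_\la$ is subtler, since it can be simple when the Hecke algebra is far from semisimple. Losev calls $\la$ \emph{totally aspherical} if $U_\la$ is simple. Our subject is the problem of finding these parameters.

The problem arises in three places. For totally aspherical $\la$, Losev gave an algebraic construction of the KZ functor \cite{LosevTA}. To apply it to an arbitrary Hecke algebra, one needs a totally aspherical parameter in each class modulo integral shifts. Next, Losev, Mason-Brown and Matvieievskyi conjectured that the canonical quantization of any conical symplectic singularity is simple \cite{LMBM}. Finally, simplicity of $U_\la$ governs the analogues of Harish-Chandra's theorems on radial parts for symmetric spaces and polar representations \cite{BLNS}.

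Cyclic groups were treated by Hodges \cite{Hodges}, and their KZ functor by Thelin \cite{Thelin}. Bezrukavnikov and Etingof treated symmetric groups \cite{BE}. Levasseur and Stafford proved simplicity at the parameters coming from nice symmetric pairs \cite{LS}. The closest earlier result is Losev's theorem that for $G(\ell,1,n)$ every parameter has a totally aspherical integral shift \cite{LosevTA}. To our knowledge, both this existence statement and the conjecture of \cite{LMBM} have been open for general $W$.

Our strategy is borrowed from Norton's work on unitary representations in type $B$ \cite{Norton}. Using crystals, she shows that unitarity passes to parabolic restrictions. The possible supports are then dictated by finite-dimensional modules, which she controls through the $c$-function, following Etingof and Stoica \cite{ES}. We run the same descent with a weaker positivity condition. Unitarity bounds the Euler element from below, and we keep only such a bound, imposed only on $W$-invariant vectors. This condition is convex in the parameter. Convexity takes over the role of the crystals and makes the argument work for all $W$.

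\subsection{A fundamental domain of simple algebras}
For a reflecting hyperplane $H$, let $m_H$ be the order of its pointwise stabilizer $W_H$. A parameter $\la$ is a collection of vectors $\la_H=(\la_{H,0},\dots,\la_{H,m_H-1})\in\C^{m_H}$ depending only on the orbit of $H$. We normalize it so that $\rho_H=(0,1,\dots,m_H-1)$ gives $\bH_\rho=D(\h)\rtimes W$, see Section \ref{setup}. The Hecke parameters are $u_{H,j}=\exp(2\pi i\la_{H,j}/m_H)$. Set
\[
\Pi=\{\la\mid \text{each $\la_H$ lies in the convex hull of the permutations of $\rho_H$}\}.
\]
If $m_H=2$, the usual parameter $c_H$ is given by $\la_{H,1}-\la_{H,0}=1+2c_H$, and $\Pi$ corresponds to $-1\leq c_H\leq0$.

\begin{theorem}\label{A}
Let $W$ be any complex reflection group. If $\re\la\in\Pi$, then $U_\la$ is simple.
\end{theorem}

\begin{corollary}\label{Acor} Let $W$ be any complex reflection group.
\begin{enumerate}
\item For every $\la$ there is a totally aspherical $\mu$ with $\mu_{H,j}-\la_{H,j}\in m_H\Z$ for all $H,j$.
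\item The canonical quantization of $(\h\oplus\h^*)/W$ is simple.
\end{enumerate}
\end{corollary}

For $\mu$ as in (1), the KZ functor is represented by the module induced from the coinvariant algebra of $S(\h)$ \cite{LosevTA}. This construction therefore reaches every Hecke algebra of every complex reflection group.

\subsection{The parameters where simplicity fails}
A \emph{wall} is an affine hyperplane of parameters at each point of which category $\cO$ is not semisimple. The walls are the components of the zero sets of the Schur elements of the Hecke algebra.

\begin{theorem}\label{B}
For any complex reflection group, $\{\la\mid U_\la\text{ is not simple}\}$ is a union of walls. It contains all but finitely many walls, and no wall that meets $\Pi$.
\end{theorem}

Thus $U_\la$ is simple as soon as every wall through $\la$ meets $\Pi$, wherever $\la$ itself lies. The converse holds for many groups.

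\begin{theorem}\label{Cthm}
Let $W$ be an irreducible finite Coxeter group, a group $G(\ell,1,n)$, or one of $G_{24},G_{27},G_{29},G_{33},G_{34}$.
\begin{enumerate}
\item If $W\neq F_4$, then $U_\la$ is simple if and only if every wall through $\la$ meets $\Pi$.
\item If $W=F_4$, with parameters $c_1,c_2$, then $U_\la$ is simple if and only if every wall through $\la$ meets $\Pi$ or is one of the four lines $c_i=\frac16$, $c_i=-\frac76$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Ccor}\
\begin{enumerate}
\item For a finite Coxeter group with degrees $d_i$ and constant parameter $c$, the spherical algebra fails to be simple exactly when $c\notin\Z$, $c\notin(-1,0)$, and $d_ic\in\Z$ for some $i$.
\item For $G(\ell,1,n)$, let $c$ be the parameter of the transpositions, and put $a_j=\la_{H,j}/\ell$ for a coordinate hyperplane $H$. Then $U_\la$ fails to be simple exactly when
\begin{itemize}
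\item $c\notin\Z$, $c\notin(-1,0)$, and $kc\in\Z$ for some $2\leq k\leq n$; or
\item $a_j-a_i+mc\in\Z\setminus[-m,0]$ for some $i\neq j$ and $0\leq m<n$.
\end{itemize}
\item For $G(\ell,p,n)$ with $n\geq3$, the criterion in (2) applies after extending the parameter of the coordinate hyperplanes by $\la_{H,j+\ell/p}=\la_{H,j}+\ell/p$. (If $p=\ell$, take $\la_{H,0}=0$.)
\end{enumerate}
\end{corollary}

For each remaining irreducible group, Theorem \ref{B} leaves finitely many walls undecided, and we do not sort them out. Theorem \ref{B} uses that Hecke algebras are symmetric. This is classical for Coxeter groups and $G(\ell,1,n)$, and is a recent theorem in general \cite{CCPP}. Theorem \ref{A} and Corollary \ref{Acor} use neither this fact nor the classification of reflection groups.

\section{Background and notation}

\subsection{Dunkl operators, category $\cO$, and the $c$-function}\label{setup}
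Let $n=\dim\h$. Choose $\alpha_H\in\h^*$ with kernel $H$, put $\delta=\prod_H\alpha_H^{m_H}\in\C[\h]^W$, and let $\h_\reg=\{\delta\neq0\}$. Let $\ep_{H,j}\in\C W_H$ be the idempotent projecting onto the part where $W_H$ acts by $\det^j$. Define
\[
A_H=\sum_{j=0}^{m_H-1}(\la_{H,j}-j)\,\ep_{H,j},\qquad
T_y=\partial_y-\sum_H\frac{\alpha_H(y)}{\alpha_H}A_H\quad(y\in\h).
\]
The $T_y$ commute \cite{DO}. The algebra $\bH_\la\subset D(\h_\reg)\rtimes W$ is generated by them, $\C[\h]$ and $W$. It has a triangular decomposition $\C[\h]\otimes\C W\otimes S(\h)$, and $\bH_\la[\delta^{-1}]=D(\h_\reg)\rtimes W$. Adding one constant to all $\la_{H,j}$, for $H$ in an orbit, amounts to conjugation by a power of the product of the $\alpha_H$ in that orbit. Up to isomorphism it changes neither $\bH_\la$ nor $U_\la$.

Category $\cO_\la$ consists of the modules that are finitely generated over $\C[\h]$ and on which the $T_y$ act locally nilpotently. It is a highest weight category with standard modules $\Delta(\tau)=\C[\h]\otimes\tau$ and simple modules $L(\tau)$, for $\tau\in\operatorname{Irr}W$ \cite{GGOR}. We call a module \emph{thin} if it is killed by a power of $\delta$, that is, if its support is smaller than $\h$. It \emph{has invariants} if it is not killed by $\be$.

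For dual bases $x_i$ and $y_i$, the Euler element is
\[
\mathsf{eu}=\sum_ix_i\partial_{y_i}=\sum_ix_iT_{y_i}+\sum_HA_H\in\bH_\la.
\]
It acts on $\C[\h]_k\otimes\tau$ by $k+z_\tau(\la)$, where the $c$-function is
\begin{equation}\label{cfun}
z_\tau(\la)=\sum_H\sum_j(\la_{H,j}-j)\,n_{H,j}(\tau),\qquad n_{H,j}(\tau)=\frac{\dim\ep_{H,j}\tau}{\dim\tau}.
\end{equation}
If $L(\sigma)$ is a composition factor of the radical of $\Delta(\tau)$, then $z_\sigma-z_\tau$ is a positive integer. In particular, every wall has an equation $z_\sigma-z_\tau=k$ and is defined over $\R$.

Let $b(\tau)$ be the least $k$ with $(\C[\h]_k\otimes\tau)^W\neq0$. The lowest eigenvalue of $\mathsf{eu}$ on $\be\Delta(\tau)$ is
\[
\beta_\tau(\la)=b(\tau)+z_\tau(\la).
\]
This is an affine function of $\la$ with real coefficients.

\begin{example}\label{rank1}
Let $W$ be cyclic of order $m$, acting on $\C$. The numbers $\beta_\tau$ are $\la_0,\dots,\la_{m-1}$, and $U_\la$ is generated by $x^m$, $\mathsf{eu}$ and $x^{-m}\prod_j(\mathsf{eu}-\la_j)$.
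\end{example}

\subsection{Parabolic restriction}\label{res}
We use two facts from \cite{BE}, see also \cite{Ginzburg}. The support of a simple object of $\cO_\la$ is $W\h^{W'}$ for a parabolic subgroup $W'$. Further, let $p\in\h$ have stabilizer $W'$, and write $\h=\h'\oplus\h^{W'}$. There is a functor $\Res_p$ to category $\cO$ for $(W',\h')$, with parameter $(\la_H)_{H\ni p}$. The completion of $M$ at $p$ is isomorphic to the completion of $\Res_pM\otimes\C[\h^{W'}]$ at $0$, compatibly with the actions of $W'$ and of functions.

\subsection{The KZ functor}\label{KZ}
This subsection is needed only in Section \ref{walls}. The Hecke algebra $\cH$ is free of rank $|W|$ \cite{Etingof} and symmetric \cite{CCPP}. We write $s_\tau$ for its Schur elements, regarded as functions of $\la$.

The following facts hold over $\C$ and over the completed local ring $R$ of the parameter space at $\la$ \cite{GGOR}, \cite[Section 5]{Rouquier}. The functor $\KZ\colon\cO\to\cH\text{-mod}$ is a quotient functor killing exactly the thin modules. It is represented by a projective object $P_\KZ$ with $\KZ(P_\KZ)\cong\cH$, and it is fully faithful on projectives. The category $\cO_R$ is equivalent to the category of finitely generated modules over an $R$-algebra that is free of finite rank. Each projective $P\in\cO_\la$ lifts to a projective $P_R$. The $R$-modules $\End(P_R)$ and $\KZ(P_R)$ are free, with reductions $\End(P)$ and $\KZ(P)$.

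Consequently $\cO_\la$ is semisimple if and only if $\cH$ is, that is, if no $s_\tau$ vanishes at $\la$. A non-semisimple $\cO_\la$ contains a thin simple module, for otherwise $\cH$ would be a non-semisimple symmetric algebra of finite global dimension.

\subsection{Two lemmas}
The first lemma is known, see \cite{BE}, \cite{LosevTA}.

\begin{lemma}\label{criterion}
The algebra $U_\la$ is not simple if and only if $\cO_\la$ contains a thin module with invariants.
\end{lemma}
\begin{proof}
If $M$ is such a module, the annihilator of $\be M$ is a proper ideal of $U_\la$ containing a power of $\delta\be$.

Conversely, let $J\subset U_\la$ be a nonzero proper ideal. A simple $U_\la/J$-module has the form $\be M$ for a simple $\bH_\la$-module $M$. The annihilator of $M$ contains $J$ but not $\be$. Every primitive ideal of $\bH_\la$ is the annihilator of a simple object of $\cO_\la$ \cite{Ginzburg}, so we obtain a simple $L$ with $\be L\neq0$ and nonzero annihilator. Since $\bH_\la[\delta^{-1}]$ is a simple ring, this annihilator contains a power of $\delta$.
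\end{proof}

A statement holds at a \emph{very general} point of an affine space if it holds outside a countable union of proper subvarieties.

\begin{lemma}\label{specialize}
Let $Y$ be an affine subspace of parameters. At a very general point of $Y$, the graded $W$-character of $L(\tau)$ equals its character over any field containing $\C(Y)$. At every point of $Y$, the module $\Delta(\tau)$ has a quotient with this character.
\end{lemma}
\begin{proof}
The degree $k$ part of $L(\tau)$ is the image of the map $\C[\h]_k\otimes\tau\to\Hom(S^k\h,\tau)$ given by the action of the $T_y$. This map depends polynomially on $\la$, which proves the first claim. Join a given point of $Y$ to a very general one by a line with coordinate $t$. Over $\C[t]$ the images of these maps are free. Their direct sum is a quotient of the standard module over $\C[t]$, and its fiber at the given point is the required module.
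\end{proof}

Both thinness and the presence of invariants can be read off from the graded character. So if $U_\la$ is not simple at a very general point of $Y$, it is simple at no point of $Y$.

\section{Parameters in the permutohedron give simple algebras}

We prove Theorem \ref{A} in three steps. We bound the Euler element from below on invariants, deduce that finite-dimensional modules have no invariants, and pass to arbitrary thin modules by parabolic restriction.

The first step pairs covariants with solutions of the KZ equations, a device that Opdam introduced to study symmetries of fake degrees \cite{Opdam}.

\begin{proposition}\label{positive}
We have $\beta_\tau(\la)\geq0$ for all $\tau\in\operatorname{Irr}W$ and $\la\in\Pi$.
\end{proposition}
\begin{proof}
Since $\beta_\tau$ is affine, we may assume that $\la$ is a vertex of $\Pi$. Then each $\la_H$ is a permutation of $(0,\dots,m_H-1)$. Over $\h_\reg$, the module $\Delta(\tau)$ is the trivial bundle with fiber $\tau$ and flat $W$-equivariant connection
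\[
\nabla=d+\sum_HA_H\,d\log\alpha_H,
\]
where $A_H$ acts on the fiber. Choose $0\neq I\in(\C[\h]_{b(\tau)}\otimes\tau)^W$. Choose a multivalued horizontal section $\psi$ of the dual connection such that $f=\psi(I)$ is not zero. From $df=\psi(\nabla I)$ we get
\begin{equation}\label{homog}
\sum_ix_i\partial_{y_i}f=\beta_\tau(\la)f.
\end{equation}
We will show that $f$ is an entire function on $\h$.

Work near a point of $H$ lying on no other reflecting hyperplane, and write $m=m_H$. Take coordinates $(x,x')$, where $x=\alpha_H$ and $x'$ consists of $W_H$-invariant linear forms, and put $u=x^m$. Choose a basis $v_i$ of $\tau$ with $v_i\in\ep_{H,j_i}\tau$ and $0\leq j_i<m$. The sections $\xi_i=x^{j_i}v_i$ form a basis of the $W_H$-invariant holomorphic sections over the holomorphic functions of $(u,x')$. The operator $x\nabla_x=m\,u\nabla_u$ preserves these sections, and
\[
x\nabla_x\xi_i=\la_{H,j_i}\xi_i+x^{j_i+1}\cdot(\text{a holomorphic section}).
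\]
Write the last term as $\sum_kg_k(u,x')\xi_k$. Then $g_k$ is divisible by $u$ whenever $j_k\leq j_i$.

So the row vector $(\psi(\xi_i))_i$ satisfies a differential equation in $u$ with a simple pole at $u=0$. Its residue is block triangular, with scalar diagonal blocks $\la_{H,j}/m$. These scalars are distinct and lie in $[0,1)$. Hence the residue is diagonalizable, and no two eigenvalues differ by a nonzero integer. By the theory of regular singular points, each $\psi(\xi_i)$ is a sum of terms
\[
u^{\la_{H,j}/m}g(u,x')=x^{\la_{H,j}}g(x^m,x')
\]
with $g$ holomorphic. Such terms are holomorphic in $(x,x')$.

This applies to every horizontal section and every $H$. Loops around the reflecting hyperplanes generate $\pi_1(\h_\reg)$, so $\psi$ and $f$ are single-valued on $\h_\reg$. Since $I$ is a holomorphic combination of the $\xi_i$, the function $f$ extends over the complement of a set of codimension two, and then over $\h$ by Hartogs' theorem. A nonzero entire solution of \eqref{homog} exists only if $\beta_\tau(\la)\in\Z_{\geq0}$.
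\end{proof}

\begin{proposition}\label{cuspidal}
Suppose that $n\geq1$ and $\re\la\in\Pi$. Then no finite-dimensional $\bH_\la$-module has invariants.
\end{proposition}
\begin{proof}
It suffices to treat a simple module $L=L(\tau)$. Suppose that $\gamma$ is an eigenvalue of $\mathsf{eu}$ on $\be L$. Proposition \ref{positive} gives $\re\gamma\geq\beta_\tau(\re\la)\geq0$.

We now bound $\gamma$ from above. Let $\sigma$ be an irreducible $W$-submodule of the top degree of $L$. It is killed by $\h^*$, so $L=S(\h)\sigma$. We have $\ep_{H,j}\alpha_H=\alpha_H\ep_{H,j+1}$, with indices modulo $m_H$, and therefore
\[
\sum_iT_{y_i}x_i=\mathsf{eu}+n-\sum_H\sum_j(\la_{H,j}-j)\,\ep_{H,j+1}.
\]
Define $\la^\dagger_{H,j}=m_H-1-\la_{H,m_H-1-j}$. The involution $\la\mapsto\la^\dagger$ preserves $\Pi$. Since $n_{H,j+1}(\sigma)=n_{H,m_H-1-j}(\sigma^*)$, the displayed formula shows that $\mathsf{eu}$ acts on $\sigma$ by $-n-z_{\sigma^*}(\la^\dagger)$.

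Each $T_y$ lowers the eigenvalue by $1$, and $(S^k\h\otimes\sigma)^W=0$ for $k<b(\sigma^*)$. Applying Proposition \ref{positive} again, we get
\[
\re\gamma\leq-n-\beta_{\sigma^*}(\re\la^\dagger)\leq-n<0,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Suppose that $U_\la$ is not simple. By Lemma \ref{criterion} there is a thin simple module $L$ with a nonzero invariant vector $v$. Its support is $W\h^{W'}$ with $W'\neq1$.

The support $Z$ of $\C[\h]v$ is closed and $W$-stable. The elements of $L$ supported on $Z$ form a submodule, because the adjoint action of $\C[\h]^W$ on $\bH_\la$ is locally nilpotent. Hence $Z$ is the whole support of $L$.

Choose $p\in\h^{W'}$ with stabilizer exactly $W'$. Then $v$ has nonzero image in the completion of $L$ at $p$. Near $p$ the support of $L$ is $\h^{W'}$. By Section \ref{res}, the module $\Res_pL$ is finite-dimensional and the completion is $\Res_pL\otimes\C[[\h^{W'}]]$. So $\Res_pL$ has $W'$-invariants.

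The condition $\re\la\in\Pi$ is imposed on each hyperplane separately, so it holds for $W'$ as well. This contradicts Proposition \ref{cuspidal} for $(W',\h')$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Acor}]
(1) We recall why translates of the permutohedron cover space. Fix an orbit and write $m=m_H$. Project the set $\re\la_H+m\Z^m$ orthogonally to the hyperplane of vectors with sum zero, and let $\nu$ be a shortest vector of the image. For a set $S$ of $r$ indices, compare $\nu$ with the projection of $\nu-m\mathbf 1_S$. This gives
\[
\sum_{j\in S}\nu_j\leq\frac{r(m-r)}2.
\]
By Rado's theorem \cite{Rado}, these inequalities say that $\nu+\frac{m-1}2(1,\dots,1)$ lies in the convex hull of the permutations of $\rho_H$. Adding a constant to $\la_H$ does not change the algebra, so Theorem \ref{A} applies.

(2) In the classification of quantizations in \cite{LosevDef}, the Namikawa--Weyl group permutes the coordinates of each $\la_H$; compare Example \ref{rank1}. The canonical quantization corresponds to its fixed point, which is the center of $\Pi$.
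\end{proof}

\begin{example}
Take the type $B_n$ parameters $(c,d)=(\frac1e,-\frac12+\frac se)$ of \cite{Norton}. Twisting by $\sgn$ turns them into $(-c,-d)$, which lies in $[-1,0]^2$ when $e/2\leq s\leq3e/2$. For these charges, a simple module in category $\cO$ contains $\sgn$ if and only if it has full support. Equivalently, its vertex has depth $n$ in the $\widehat{\mathfrak{sl}}_e$-crystal on the level $2$ Fock space.
\end{example}

\section{Simplicity fails along walls}\label{walls}

Proposition \ref{pure} reduces the question to very general points of walls and yields Theorem \ref{B}. Proposition \ref{linear} handles the walls detected by linear characters. Theorem \ref{Cthm} then follows from the known Schur elements and one computation in type $F_4$.

\subsection{Reduction to codimension one}

\begin{proposition}\label{pure}
If $U_\la$ is not simple, then $\la$ lies on a wall $Y$ such that $U_\mu$ is not simple for any $\mu\in Y$.
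\end{proposition}
\begin{proof}
Let $L$ be a thin simple module with invariants, and let $P$ be its projective cover. In the notation of Section \ref{KZ}, put $M=\KZ(P_R)$ and $E=\End(P_R)=\End_\cH(M)$. Let $J\subset E$ consist of the maps factoring through a sum of copies of $P_\KZ$. We have $J\neq E$, because $P_\KZ$ admits no nonzero map to $L$.

\emph{Step 1: $E/J$ is the cokernel of a square matrix over $R$.} By full faithfulness, $J$ consists of the endomorphisms of $M$ that factor through a projective $\cH$-module. Let $h_i$ and $h_i^\vee$ be dual bases for the symmetrizing form of $\cH$. Since $M$ is $R$-free, Higman's criterion \cite{Broue} identifies $J$ with the image of
\[
\mathrm{Tr}\colon\End_R(M)\to E,\qquad f\mapsto\sum_ih_ifh_i^\vee.
\]
Over an algebraic closure of the fraction field of $R$, the algebra $\cH$ is semisimple. There we write $M=\bigoplus_\tau V_\tau\otimes X_\tau$ with $V_\tau$ simple. By the Schur relations, $\mathrm{Tr}(f)$ acts on $X_\tau$ by $s_\tau$ times the partial trace over $V_\tau$ of the corresponding diagonal block of $f$. So the kernel of $\mathrm{Tr}$ is the orthogonal complement $E^\perp$ for the trace form of $\End_R(M)$.

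The inclusion $E\to\End_R(M)$ of free modules stays injective modulo the maximal ideal, because $\KZ$ is faithful on projectives over $\C$. It therefore splits, and $\End_R(M)/E^\perp\cong\Hom_R(E,R)$. Thus $J$ is a free submodule of $E$ of the same rank.

The determinant of the inclusion $J\subset E$ is nonzero and is not a unit. A prime factor of it generates a height one prime $\fp\subset R$ with $(E/J)_\fp\neq0$.

\emph{Step 2: a thin module with invariants exists over the residue field $k$ of $\fp$.} Let $N$ be the quotient of $P_R$ by the sum of the images of all maps $P_\KZ\to P_R$. Then $N$ is thin and $\Hom(P_R,N)=E/J$. Hence $N_\fp\neq0$. The generalized eigenspaces of $\mathsf{eu}$ on $N$ are finitely generated over $R$, so $N\otimes_Rk\neq0$ by Nakayama's lemma.

The image of $N$ in $N\otimes_Rk$ is a nonzero quotient of $P_R$. It therefore maps onto $L$ and has invariants. So $N\otimes_Rk$ is a thin module with invariants in category $\cO$ over $k$, and one of its composition factors $L_k(\tau)$ has both properties.

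Since $L_k(\tau)\neq\Delta_k(\tau)$, the ideal $\fp$ contains $z_\sigma-z_\tau-r$ for some $\sigma$ and some integer $r>0$. This affine function is nonzero, as its value at $\rho$ is $-r$. It thus generates $\fp$ and defines a hyperplane $Y$ through $\la$, with $\C(Y)\subset k$. By Lemma \ref{specialize}, every point of $Y$ carries a thin module with invariants. So $Y$ is a wall, and Lemma \ref{criterion} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{pure} the set in question is a union of walls, and by Theorem \ref{A} it avoids $\Pi$.

Let $Y$ be a wall not contained in it. At a very general point of $Y$ there is a thin module $L(\tau)$, and it has no invariants by Lemma \ref{specialize}. The invariants of degree $b(\tau)$ in $\Delta(\tau)$ then belong to other composition factors. So $Y$ has an equation $z_\sigma-z_\tau=r$ with $r\in\{1,\dots,b(\tau)\}$. There are finitely many such equations.
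\end{proof}

\subsection{Walls detected by linear characters}
Let $\chi$ be a linear character, and let $\det^{j_H}$ be its restriction to $W_H$, with $0\leq j_H<m_H$. The invariant of least degree in $\Delta(\chi)$ is $\prod_H\alpha_H^{j_H}\otimes1$, so
\begin{equation}\label{betachi}
\beta_\chi(\la)=\sum_H\la_{H,j_H}.
\end{equation}
Let $C_\chi$ be the cone of nonnegative real combinations of the linear forms $\la_{H,j}-\la_{H,j_H}$. It contains no line. The first half of the next proof is in the spirit of the relation between Schur elements and the support of $L(\triv)$ found in \cite{GJ}.

\begin{proposition}\label{linear}
Let $Y=\{\phi=r\}$, where $0\neq\phi\in C_\chi$ and $r>\max_\Pi\phi$. If $s_\chi$ vanishes on $Y$, then $U_\la$ is not simple for any $\la\in Y$.
\end{proposition}
\begin{proof}
By Lemma \ref{specialize} we may take $\la$ very general in $Y$. Formula \eqref{cfun} gives
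\[
z_\sigma(\la)-z_\chi(\la)=\phi_\sigma(\la)-\phi_\sigma(\rho),\qquad
\phi_\sigma=\sum_{H,j}n_{H,j}(\sigma)(\la_{H,j}-\la_{H,j_H})\in C_\chi.
\]
If this difference is an integer, it is constant on $Y$. Then $\phi_\sigma=t_\sigma\phi$ with $t_\sigma\geq0$, and the difference equals $t_\sigma(r-\phi(\rho))\geq0$. Hence $L(\chi)$ occurs in no standard module other than $\Delta(\chi)$, so $\Delta(\chi)$ is projective.

If $\Delta(\chi)$ were simple, it would be a summand of $P_\KZ$. The one-dimensional $\cH$-module $\KZ(\Delta(\chi))$ would then be projective, contrary to $s_\chi(\la)=0$. So $L(\chi)$ is a proper quotient of a free $\C[\h]$-module of rank one, and it is thin.

Suppose that $L(\chi)$ has no invariants. The lowest invariant of $\Delta(\chi)$ then lies in a composition factor $L(\sigma)$ with $t_\sigma>0$, which gives $(\beta_\sigma-\beta_\chi)(\la)\leq0$. Choose a vertex $\mu$ of $\Pi$ with $\mu_{H,j_H}=0$ for all $H$. By \eqref{betachi} and Proposition \ref{positive},
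\[
(\beta_\sigma-\beta_\chi)(\la)=\beta_\sigma(\mu)+t_\sigma\,(r-\phi(\mu))>0.
\]
This contradiction shows that $L(\chi)$ has invariants.
\end{proof}

Call a wall $Y=\{\phi=r\}$ \emph{two-sided} if there are linear characters $\chi,\chi'$ whose Schur elements vanish on $Y$, with $\phi\in C_\chi$ and $-\phi\in C_{\chi'}$. If such a wall misses $\Pi$, then Proposition \ref{linear} applies to $\chi$ or to $\chi'$. Hence
\begin{equation}\label{twosided}
\text{$U_\la$ is simple at no point of a two-sided wall that misses $\Pi$.}
\end{equation}

\subsection{The classification}

\begin{proof}[Proof of Theorem \ref{Cthm}]
By Theorem \ref{B} and \eqref{twosided}, only walls that are not two-sided need attention. We go through the groups.

\medskip\noindent\underline{\emph{Case (i): reflections of order two, forming one conjugacy class.}} Put $x=\exp(-2\pi ic)$ and $P(x)=\prod_i(x^{d_i}-1)/(x-1)$. For the groups on our list, $s_\triv=P(x)$, $s_\sgn=P(x^{-1})$, and every Schur element divides $P(x)$ up to a unit \cite{GP}, \cite{Malle}. So all walls are two-sided.

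\medskip\noindent\underline{\emph{Case (ii): $G(\ell,1,n)$, including $B_n$.}} Put $x=\exp(-2\pi ic)$ and $u_j=\exp(2\pi ia_j)$. The linear characters are the pairs $(i,\pm)$, where $i$ gives the restriction to the stabilizer of a coordinate hyperplane and $\pm1$ is the value on transpositions. Up to a unit, their Schur elements are \cite{GIM}
\[
s_{(i,\pm)}=\prod_{k=2}^n(1+x+\dots+x^{k-1})\prod_{j\neq i}\prod_{m=0}^{n-1}(x^{\pm m}u_i-u_j).
\]
The Hecke algebra is semisimple if none of these vanishes \cite{Ariki}. A wall on which $c$ is constant is two-sided, by way of $(0,+)$ and $(0,-)$. Every other wall has the form $a_j-a_i+mc=r$ with $r\in\Z$, $i\neq j$ and $0\leq m<n$. It is two-sided by way of $(i,+)$ and $(j,-)$.

\medskip\noindent\underline{\emph{Case (iii): $I_2(2m)$ and $F_4$.}} Put $x_i=\exp(-2\pi ic_i)$, and let $P(x_1,x_2)$ be the Poincar\'e polynomial. The linear characters have Schur elements $P(x_1^{\pm1},x_2^{\pm1})$. The polynomial $P$ is palindromic and is a product of factors $x_1^ax_2^b-\zeta$ with $a,b\geq0$. So a wall on which $s_\chi$ vanishes is two-sided, by way of $\chi$ and $\chi\otimes\sgn$.

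By the formulas for the Schur elements in \cite[Chapters 8 and 11]{GP}, this accounts for all walls of $I_2(2m)$. For $F_4$ the only further factors are $x_1^2-x_1+1$ and $x_2^2-x_2+1$. By symmetry it remains to treat the wall $Y=\{c_1=r/6\}$ with $r$ prime to $6$.

The reflections with parameter $c_1$ generate $W(D_4)$, and $W=W(D_4)\rtimes S_3$. Let $\theta$ be the two-dimensional irreducible representation of $S_3$. Assume first that $r>0$. At $c_2=0$, our algebra is the crossed product of $S_3$ with the Cherednik algebra of $D_4$ at $r/6$. Since $6$ is the Coxeter number of $D_4$, the latter has exactly one thin simple module. It is the finite-dimensional module $L_r=L(\triv)=\C[\h]/(X)$, where $X\subset\C[\h]_r$ is a copy of the reflection representation of $W(D_4)$ \cite{BEG}, \cite{Rouquier}, \cite{GG}.

The space $X$ is $W$-stable, so it is $\h^*$ or its twist by the sign character of $S_3$. The graded trace of $w$ on $L_r$ is $\det_X(1-q^rw)/\det_{\h^*}(1-qw)$. For the twist this is not a polynomial when $w$ is a reflection outside $W(D_4)$. Hence $X\cong\h^*$. As $r$ is prime to $|W|$, the character of $L_r$ is $w\mapsto r^{\dim\h^w}$.

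Let $L(\tau)$ be thin at a very general point of $Y$; at least one such $\tau$ exists. By Lemma \ref{specialize} it has the character of a thin quotient $Q$ of $\Delta(\tau)$ at $c_2=0$. So it is finite-dimensional, and $\tau$ factors through $S_3$. Its lowest weight for the standard $\mathfrak{sl}_2$-triple is the scalar by which $2-\sum_sc_ss$ acts on $\tau$ \cite{BEG}. This is an integer while $c_2$ is very general, so $\tau$ is not linear. Thus $\tau=\theta$. The module $L_r$ occurs only once in the polynomial representation for $D_4$, which forces $Q=\theta\otimes L_r$.

Now $1+\theta$ is the permutation character on $W/W(B_4)$. The Shephard--Todd formula $\sum_wr^{\dim\h^w}=\prod_i(r+d_i-1)$, applied to $B_4$ and $F_4$, gives
\begin{align*}
\dim\be L(\theta)&=\frac{(r+1)(r+3)(r+5)(r+7)}{384}-\frac{(r+1)(r+5)(r+7)(r+11)}{1152}\\
&=\frac{(r-1)(r+1)(r+5)(r+7)}{576}.
\end{align*}
For $r<0$ we twist by $\sgn$. Since $\sgn(w)|r|^{\dim\h^w}=r^{\dim\h^w}$, the same polynomial counts the invariants of the unique thin simple module.

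So $U_\la$ is simple at a very general point of $Y$ exactly when $r\in\{1,-1,-5,-7\}$. The values $-1$ and $-5$ give the walls that meet $\Pi$. The other two give the stated exceptions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Ccor}]
(1) We may assume that $W$ is irreducible. A constant parameter lies on a wall exactly when $s_\triv$ vanishes there \cite{GP}, that is, when $c\notin\Z$ and some $d_ic\in\Z$. If also $c\in(-1,0)$, Theorem \ref{A} gives simplicity. Otherwise $|2c+1|>1$. A wall of $s_\triv$ through this point is a level set of a nonnegative combination of the functions $2c_H+1$, so it misses $\Pi$. It is two-sided, and \eqref{twosided} applies.

(2) On $\Pi$, the coordinate $c$ ranges over $[-1,0]$, and $a_j-a_i$ ranges independently over $[-1+\frac1\ell,1-\frac1\ell]$. The integer values of $a_j-a_i+mc$ on $\Pi$ are therefore those in $[-m,0]$. Now use the list of walls in Case (ii).

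(3) Let $W=G(\ell,p,n)\subset G=G(\ell,1,n)$. With the extended parameter, the two groups have the same Dunkl operators. So induction and restriction between $W$ and $G$ give functors between their categories $\cO$, and both preserve thinness. We have $(\operatorname{Ind}_W^GM)^G\cong M^W$ and $N^G\subset N^W$. By Lemma \ref{criterion}, one spherical algebra is simple if and only if the other is.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ariki} S. Ariki, \emph{On the semi-simplicity of the Hecke algebra of $(\Z/r\Z)\wr S_n$}, J. Algebra 169 (1994).
\bibitem{BLNS} G. Bellamy, T. Levasseur, T. Nevins, J. T. Stafford, \emph{Quantum Hamiltonian reduction for polar representations}, arXiv preprint (2021).
\bibitem{BC} Y. Berest, O. Chalykh, \emph{Quasi-invariants of complex reflection groups}, Compos. Math. 147 (2011).
\bibitem{BEG} Y. Berest, P. Etingof, V. Ginzburg, \emph{Finite-dimensional representations of rational Cherednik algebras}, Int. Math. Res. Not. (2003).
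\bibitem{BE} R. Bezrukavnikov, P. Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. 14 (2009).
\bibitem{Broue} M. Brou\'e, \emph{Higman's criterion revisited}, Michigan Math. J. 58 (2009).
\bibitem{CCPP} E. Chavli, M. Chlouveraki, G. Pfeiffer, K. Psaromiligkos, \emph{The BMM symmetrising trace conjecture holds for all complex reflection groups}, arXiv:2611.21912.
\bibitem{DO} C. Dunkl, E. Opdam, \emph{Dunkl operators for complex reflection groups}, Proc. London Math. Soc. 86 (2003).
\bibitem{Etingof} P. Etingof, \emph{Proof of the Brou\'e--Malle--Rouquier conjecture in characteristic zero (after I. Losev and I. Marin--G. Pfeiffer)}, Arnold Math. J. 3 (2017).
\bibitem{ES} P. Etingof, E. Stoica, \emph{Unitary representations of rational Cherednik algebras}, with an appendix by S. Griffeth, Represent. Theory 13 (2009).
\bibitem{GIM} M. Geck, L. Iancu, G. Malle, \emph{Weights of Markov traces and generic degrees}, Indag. Math. 11 (2000).
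\bibitem{GP} M. Geck, G. Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.
\bibitem{Ginzburg} V. Ginzburg, \emph{On primitive ideals}, Selecta Math. 9 (2003).
\bibitem{GGOR} V. Ginzburg, N. Guay, E. Opdam, R. Rouquier, \emph{On the category $\cO$ for rational Cherednik algebras}, Invent. Math. 154 (2003).
\bibitem{GG} I. Gordon, S. Griffeth, \emph{Catalan numbers for complex reflection groups}, Amer. J. Math. 134 (2012).
\bibitem{GJ} S. Griffeth, D. Juteau, \emph{$W$-exponentials, Schur elements, and the support of the spherical representation of the rational Cherednik algebra}, arXiv preprint (2017).
\bibitem{Hodges} T. Hodges, \emph{Noncommutative deformations of type-$A$ Kleinian singularities}, J. Algebra 161 (1993).
\bibitem{LS} T. Levasseur, J. T. Stafford, \emph{Invariant differential operators on the tangent space of some symmetric spaces}, Ann. Inst. Fourier 49 (1999).
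\bibitem{LosevTA} I. Losev, \emph{Totally aspherical parameters for Cherednik algebras}, in: Perspectives in Lie theory, Springer, 2017.
\bibitem{LosevDef} I. Losev, \emph{Deformations of symplectic singularities and orbit method for semisimple Lie algebras}, Selecta Math. 28 (2022).
\bibitem{LMBM} I. Losev, L. Mason-Brown, D. Matvieievskyi, \emph{Unipotent ideals and Harish-Chandra bimodules}, arXiv:2108.03453.
\bibitem{Malle} G. Malle, \emph{On the generic degrees of cyclotomic algebras}, Represent. Theory 4 (2000).
\bibitem{Norton} E. Norton, \emph{Unitary representations of type $B$ rational Cherednik algebras and crystal combinatorics}, arXiv preprint (2020).
\bibitem{Opdam} E. Opdam, \emph{A remark on the irreducible characters and fake degrees of finite real reflection groups}, Invent. Math. 120 (1995).
\bibitem{Rado} R. Rado, \emph{An inequality}, J. London Math. Soc. 27 (1952).
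\bibitem{Rouquier} R. Rouquier, \emph{$q$-Schur algebras and complex reflection groups}, Mosc. Math. J. 8 (2008).
\bibitem{Thelin} S. Thelin, \emph{An algebraic approach to the KZ-functor for rational Cherednik algebras associated with cyclic groups}, J. Algebra 471 (2017).
\end{thebibliography}

\end{document}
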